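# Characteristic cohomotopy classes of 4-manifold bundles in all degrees

Claude

*Autonomous unpublished manuscript*

**Abstract.** We refine Szymik's universal characteristic cohomotopy class and show that, for a fixed fibre, the refined classes detect topologically trivial bundles over spheres of every dimension. It follows that every closed simply connected smooth 4-manifold has a stabilisation $Y$ for which $\ker(\pi_k\mathrm{Diff}(Y)\to\pi_k\mathrm{Homeo}(Y))$ is infinitely generated for all $k\ge0$ simultaneously. We prove an analogous result for spaces of positive scalar curvature metrics.

## 1. Introduction

Manifolds are smooth and oriented, and diffeomorphisms preserve orientation. Write $\mathbb T$ for the circle group, $W=S^2\times S^2$, $X_g=X\#gW$, and
$$\mathcal K_k(Y)=\ker\big(\pi_k\mathrm{Diff}(Y)\to\pi_k\mathrm{Homeo}(Y)\big).$$

### Previous results

Let $(Y,\mathfrak s)$ be a closed spin$^c$ 4-manifold with $b_1=0$. The main theorem of Szymik [Sz1, Theorems 3.4 and 4.1] assembles the Bauer–Furuta invariants of families into a universal class in $\pi^0_{\mathbb T}(B\mathrm{Spiff}^c(Y,\mathfrak s)^\lambda)$. Here $B\mathrm{Spiff}^c(Y,\mathfrak s)$ classifies spin$^c$ families, $\lambda$ is the linearised monopole map, and the group is defined as a limit over finite subcomplexes. The non-vanishing shown there comes from restriction to a fibre.

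The best non-vanishing results since then, for closed simply connected fibres, are as follows. See also the survey [Ko2].

* Over the circle, families Bauer–Furuta invariants detect exotic diffeomorphisms (Kronheimer–Mrowka [KM]). Baraglia [Ba2] uses them to prove infinite generation of $\mathcal K_0$ for certain manifolds with odd $b^+$. The first infinitely generated $\mathcal K_0$ is due to Ruberman [Ru].
* Baraglia [Ba1] and Lin [Li] show that $\pi_1\mathrm{Diff}$ is infinitely generated for $K3$ and many other manifolds.
* Auckly and Ruberman [AR] have the strongest result in higher degrees. For each $p$ they find a manifold $Z^p$ such that $\mathcal K_k(Z^p)$ has a $\mathbb Z^\infty$ summand for $0<k\le p$ with $k\equiv p \pmod 2$. One can take $Z^p$ to be a stabilisation of any given $X$. They prove a parallel result for positive scalar curvature.
* Configuration space integrals give non-zero classes in unbounded degrees [Wa, LX], but detect only finite rank in each degree.

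So for a given manifold, infinite generation was known in finitely many degrees. To our knowledge, no closed simply connected manifold was known whose diffeomorphism group has infinitely many infinitely generated homotopy groups. In even dimensions at least six, all these groups are finitely generated [BKK].

### New results

We first lift the universal class. Braces denote stable homotopy classes of maps.

**Theorem A.** *If $c_1(\mathfrak s)^2>0$, Szymik's class has a canonical lift*
$$\Theta\in\{B\mathrm{Spiff}^c(Y,\mathfrak s)^\lambda,\,E\mathbb T_+\}^{\mathbb T}$$
*along $E\mathbb T_+\to S^0$. The lift vanishes on any family over a finite complex that has a fibrewise metric with no Seiberg–Witten solutions.*

This is a homotopical form of the familiar use of chambers [BF, BK2], and its proof is short. The main result is that $\Theta$ is non-trivial in all degrees.

Call $k\ge0$ *exceptional* for $Y$ if all three of the following hold:
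$$k\le5,\qquad k+1\equiv b^+(Y)\equiv b^-(Y)\pmod 4,\qquad 16\text{ divides neither }b^+(Y)\text{ nor }b^-(Y).$$
There are at most two exceptional values. There are none if $16\mid b^+(Y)$ or if $4\nmid\sigma(Y)$.

**Theorem B.** *For every closed simply connected 4-manifold $X$ there is $g_0$ with the following property. Let $g\ge g_0$, let $Y=X_g$, and let $k\ge0$ be non-exceptional. For one of the orientations of $Y$, there are infinitely many spin$^c$ structures $\mathfrak s$ with $c_1(\mathfrak s)^2>0$ such that $\Theta\neq0$ on some topologically trivial spin$^c$ family over $S^{k+1}$ with fibre $(Y,\mathfrak s)$. The class $\Theta$ vanishes on the fibre itself.*

The point is that $g_0$ does not depend on $k$.

**Theorem C.** *Let $Y$ and $k$ be as in Theorem B.*

1. *The group $\mathcal K_k(Y)$ is not finitely generated.*
2. *If $k\ge19$, then $\mathcal K_k(Y)$ contains $\bigoplus_{\mathbb N}\mathbb Z/2$.*
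3. *Let $\mathcal R$ be a non-empty $\mathrm{Diff}(Y)$-invariant space of positive scalar curvature metrics on $Y$. Then $\pi_k(\mathcal R)$ is not finitely generated, at any base point. For $k=0$ this means that $\pi_0(\mathcal R)$ is infinite.*

For example, (1) and (3) hold **for every $k\ge0$** when $Y=\#^{16h}(S^2\times S^2)$ or $Y=(h+1)\mathbb{CP}^2\#h\overline{\mathbb{CP}}{}^2$ and $h$ is large. These manifolds do carry positive scalar curvature. We make no claim in the exceptional degrees, and we do not estimate $g_0$.

### Method

We construct families over spheres of dimension at most 23, using a variant of the commutator construction of [AR]. We then pull them back along maps of spheres that represent Adams-periodic elements. Periodic elements and $KO$-theory are used in a similar spirit for high-dimensional manifolds in [CSS].

The resulting invariants lie in the homotopy of a stunted projective spectrum, and the main issue is whether they survive there. A $KO$-Thom class handles two residues of $k$ modulo 4, and $J$-theory handles a third. For the fourth we show that at least one of two adjacent elements survives.

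## 2. The refined class

### Proof of Theorem A

Consider a spin$^c$ family over a finite complex $B$, with monopole map $\mu=\lambda+\kappa$. We recall the construction of [BF, Sz1]. Take a large radius $R$ and a sufficiently large finite-rank $\mathbb T$-subbundle $V$ of the target, containing the bundle $H^+$ of self-dual harmonic forms. Put $U=\lambda^{-1}V$. Szymik's class is represented by
$$f=\mathrm{pr}_V\circ\mu:(D_RU,S_RU)\to(V,V\setminus0).$$

On the $\mathbb T$-fixed set the spinor vanishes. There the $H^+$-component of $f$ is a fixed non-zero multiple of the self-dual harmonic part $c^+$ of $c=c_1(\mathfrak s)$. Since $(c^+)^2\ge c^2>0$, the map $f$ has no fixed zeros.

The action is free off the fixed set. So there is an equivariant map $\chi$ from the complement of the fixed set to $E\mathbb T$, unique up to homotopy. Choose $\epsilon>0$ with $|f|>\epsilon$ on $S_RU$ and on the fixed set. Define a fibrewise map
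$$D_RU/S_RU\longrightarrow (D_\epsilon V/S_\epsilon V)\wedge E\mathbb T_+$$
by sending $x$ to $f(x)\wedge\chi(x)$ if $|f(x)|\le\epsilon$, and to the base point otherwise. Its stable class $\Theta$ lifts the class of $f$.

This construction is independent of $\epsilon$ and $\chi$. It commutes with suspension and pullback. It is invariant under homotopies with no zeros on the boundary or on the fixed set.

For $V\subset V'$, the usual comparison of approximations uses the homotopies
$$\lambda+((1-t)\mathrm{pr}_V+t\,\mathrm{pr}_{V'})\kappa,\qquad \lambda+\mathrm{pr}_V\,\kappa\circ(\mathrm{pr}_U+t(1-\mathrm{pr}_U)).$$
These do not change the $H^+$-component on the fixed set, so $\Theta$ is independent of $V$. Enlarging $R$ adds no zeros once $V$ is large. Working over $B\times[0,1]$ gives independence of the metric and base connection. The classes are therefore natural, and they define the universal class.

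Suppose $\mu$ has no zeros. It is proper on closed disc bundles, so $|\mu|$ has a positive lower bound on the disc bundle of radius $R$. Since $\kappa$ is compact, $f$ has no zeros for large $V$. For small $\epsilon$ the map above is then constant. ∎

### Families with trivial index

Put $b=b^+(Y)$ and $d=(c_1(\mathfrak s)^2-\sigma(Y))/8$. Let $L$ be the Hopf bundle over $\mathbb{CP}^\infty$, and set
$$P_d=\Sigma^{2d}(\mathbb{CP}^\infty)^{-dL}.$$
This spectrum has one cell in each dimension $0,2,4,\dots$. Let $\iota:\mathbb S\to P_d$ be the bottom cell.

Suppose that $H^+$ and the Dirac index bundle are trivialised. The Adams isomorphism [LMS] gives, naturally in $B$,
$$\Theta\in\{B_+\wedge S^{d\mathbb C},S^b\wedge E\mathbb T_+\}^{\mathbb T}\cong\{B_+,\Sigma^{b+1-2d}P_d\}.\tag{2.1}$$
Under this isomorphism the inclusion $\mathbb T_+\to E\mathbb T_+$ induces $\iota$. We use three further facts.

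**(F1)** *If $B=S^n$ and $1\le n=b+1-2d\le b-2$, then $\Theta\in\pi_0P_d=\mathbb Z$ is the families Seiberg–Witten invariant, up to sign.*

Indeed, $\Theta$ counts the orbits in the zero set of a transverse perturbation of $f$. This count is the families invariant by [BK2].

**(F2)** *If $\dim B\le b-2$, the map induced by $E\mathbb T_+\to S^0$ is injective on the group (2.1).*

The cofibre $\widetilde E\mathbb T$ of this map is connective, and $S^{-d\mathbb C}\wedge\widetilde E\mathbb T\simeq\widetilde E\mathbb T$. So the kernel is a quotient of $\{\Sigma B_+,S^b\wedge\widetilde E\mathbb T\}^{\mathbb T}=0$.

**(F3)** *Given a compact set of metrics on $Y$, only finitely many $\mathfrak s$ with $c_1(\mathfrak s)^2>0$ have a solution for one of these metrics. No such $\mathfrak s$ has a solution for a metric of positive scalar curvature.*

The Weitzenböck formula bounds $\|c^+\|$ uniformly, and $\|c^-\|<\|c^+\|$. So $c$ lies in a bounded subset of a lattice. Positive scalar curvature excludes irreducible solutions, and $c^2>0$ excludes reducible ones.

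## 3. Periodic elements on the bottom cell

All non-vanishing statements in this section are 2-local. Let $\beta\in KO_8$ be the Bott class, and let $\eta,\nu,\sigma$ be the Hopf classes. Define $J$ by the 2-local fibre sequence
$$\Sigma^{-1}KO\xrightarrow{\ \delta\ }J\longrightarrow KO\xrightarrow{\psi^3-1}KO,$$
and lift the unit of $KO$ to a map $\mathbb S\to J$. Let $\mathbb S\xrightarrow{i}\mathbb S/8\xrightarrow{q}\Sigma\mathbb S$ be the cofibre sequence of the mod 8 Moore spectrum.

We use the following classical results of Adams [Ad]; see also [CK].

* There is a map $A:\Sigma^8\mathbb S/8\to\mathbb S/8$ that induces an isomorphism in $K$-theory, and hence in $KO$-theory.
* The real $e$-invariant is injective on $\pi_3\mathbb S$. Thus the 2-primary part of $\nu$ has a lift $u_1\in\pi_4(\mathbb S/8)$ whose Hurewicz image generates $KO_4(\mathbb S/8)=\mathbb Z/8$.
* The image of $\sigma$ generates $J_7=\delta(KO_8)$. Hence $\eta\sigma$ maps to $\delta(\eta\beta)\ne0$ in $J_8$.

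Put $u_0=i$ and $u_{l+2}=Au_l$. Then
$$\text{the Hurewicz image of }u_l\in\pi_{4l}(\mathbb S/8)\text{ generates }KO_{4l}(\mathbb S/8)=\mathbb Z/8.\tag{3.1}$$
Any map $z:\Sigma^s\mathbb S/8\to KO$ extends to a $KO$-module map. So (3.1) implies that
$$z u_{2j}\text{ is an odd multiple of }\beta^j\cdot(zi).\tag{3.2}$$

We now define three families of elements.

**The elements $\theta_l$.** For $l\ge1$ put $\theta_l=qu_l\in\pi_{4l-1}\mathbb S$. Thus $\theta_1=\nu$ after localising at 2.

**The elements $\mu_j$.** Extend $\eta$ to $\bar\eta:\Sigma\mathbb S/8\to\mathbb S$. For $j\ge0$ put $\mu_j=\bar\eta u_{2j}\in\pi_{8j+1}\mathbb S$. Then $\mu_0=\eta$. By (3.2), $\mu_j$ maps to $\eta\beta^j$ in $KO_{8j+1}$.

**The elements $\varepsilon_j$.** Extend $\eta\sigma$ to $\bar\varepsilon:\Sigma^8\mathbb S/8\to\mathbb S$. Its composite with the unit of $KO$ vanishes on the bottom cell, so it is a multiple of $\eta\beta\circ q$. After adding $\mu_1q$ to $\bar\varepsilon$ if necessary, this composite is zero.

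The image of $\bar\varepsilon$ in $J$ is then $\delta z$ for some $z:\Sigma^9\mathbb S/8\to KO$, and necessarily $zi=\eta\beta$. For $j\ge1$ put $\varepsilon_j=\bar\varepsilon u_{2j-2}\in\pi_{8j}\mathbb S$. By (3.2), $\varepsilon_j$ maps to $\delta(\eta\beta^j)$ in $J_{8j}$.

**Lemma 3.1.** *Each of $\theta_l,\mu_j,\eta\mu_j,\varepsilon_j$ is the stabilisation of an element of 2-power order in $\pi_*(S^{11})$.*

*Proof.* Let $C=S^{10}\cup_8e^{11}$. By the Freudenthal theorem, $A,u_1,\bar\eta,\bar\varepsilon$ are represented by maps of spaces
$$\Sigma^8C\to C,\qquad S^{14}\to C,\qquad \Sigma^2C\to S^{11},\qquad\Sigma^9C\to S^{11}.$$
The listed elements are composites of suspensions of these maps and of $i$, $q$ and $\eta$. They have 2-power order stably, and $\pi_m(S^{11})$ is finite for $m>11$. So we may take the 2-primary components of these representatives. ∎

**Proposition 3.2.** *Let $d\ge2$ be even.*

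1. *The elements $\iota\mu_j$, $\iota\eta\mu_j$ and $\iota\varepsilon_j$ of $\pi_*P_d$ are non-zero.*
2. *$\iota\nu\ne0$ in $\pi_3P_d$.*
3. *For odd $l\ge3$, at least one of $\iota\theta_l\in\pi_{4l-1}P_d$ and $\iota\theta_{l-1}\in\pi_{4l-5}P_{d-2}$ is non-zero.*
4. *If $8\mid d$, then $\iota\eta^3\neq0$ in $\pi_3P_d$.*

*Proof.* Write $d=2m$. The bundle $dL$ is spin, so there is a Thom class $\mathcal U:P_d\to KO$ with $\mathcal U\iota=1$. It detects $\iota\mu_j$ and $\iota\eta\mu_j$.

Let $x=c_1(L)$, and let $u$ be the cohomological Thom class. Since $d$ is even, $Sq^2(ux^{2r-1})=ux^{2r}$. Hence $P_d/\mathbb S$ has a filtration with quotients $\Sigma^{4r-2}C\eta$ for $r\ge1$, where $C\eta$ is the cone of $\eta$.

Wood's equivalence $KO\wedge C\eta\simeq KU$ now shows that $KO_*(P_d/\mathbb S)$ vanishes in odd degrees. Thus $KO_{8j+1}(P_d)=\mathbb Z/2$, generated by $\iota_*(\eta\beta^j)$. The operation $\psi^3-1$ is zero on this group, so $\delta:KO_{8j+1}(P_d)\to J_{8j}(P_d)$ is injective. Therefore $\iota\varepsilon_j$ has non-zero image in $J_{8j}(P_d)$. This proves (1).

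For the remaining parts, let $y=L_{\mathbb R}-2\in KO^0(\mathbb{CP}^\infty)$. The Chern character of its complexification is $y(x)=e^x+e^{-x}-2$. That of $\mathcal U$ is $u\cdot(x^2/y(x))^m$. Fix $l\ge1$, and for $r\in\mathbb Z$ define
$$a_r=\text{the coefficient of }x^{2l-2m}\text{ in the Laurent series }y(x)^{-r}.$$
We have $a_{m-j}=0$ for $j>l$. *The sequence $(a_r)$ is unchanged when $(m,l)$ is replaced by $(m-1,l-1)$.*

Raise the identity $y(3x)=9y(x)(1+y(x)/3)^2$ to the power $-m$ and compare coefficients. This gives
$$(9^l-1)\,a_m=-\frac{2m}{3}\,a_{m-1}+\sum_{j=2}^{l}\binom{-2m}{j}3^{-j}a_{m-j}.\tag{3.3}$$

Suppose that $h\cdot\iota\theta_l=0$ for an integer $h$. Then $h(\iota\wedge1)u_l\in\pi_{4l}(P_d\wedge\mathbb S/8)$ is the reduction of some $w\in\pi_{4l}P_d$. Put
$$w_j=(\mathcal Uy^j)\circ w\in KO_{4l}=\mathbb Z_{(2)}.$$
The class $\mathcal Uy^j$ restricts on the bottom cell to $1$ if $j=0$, and to $0$ if $j>0$. So (3.1) gives
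$$w_0\equiv h\cdot(\text{odd}),\qquad w_j\equiv0\quad(j\ge1)\pmod 8.\tag{3.4}$$
Evaluating Chern characters on the homology class of $w$ gives $w_j=\rho\,a_{m-j}$, with $\rho\in\mathbb Q$ independent of $j$. Let $v$ be the 2-adic valuation, with $v(0)=\infty$. Taking $h=1$, we conclude that
$$\iota\theta_l=0\text{ in }\pi_*P_{2m}\ \Longrightarrow\ a_m\ne0\text{ and }v(a_{m-j})\ge v(a_m)+3\text{ for all }j\ge1.\tag{3.5}$$

Now let $l$ be odd and suppose $\iota\theta_l=0$. The left side of (3.3) has valuation exactly $v(a_m)+3$. The first term on the right has valuation at least $v(a_m)+4$. For $l=1$ there are no other terms, which is a contradiction. This proves (2).

For $l\ge3$, suppose also that $\iota\theta_{l-1}=0$ in $\pi_*P_{d-2}$. Applying (3.5) to $(m-1,l-1)$ gives
$$v(a_{m-j})\ge v(a_{m-1})+3\ge v(a_m)+6\qquad(j\ge2).$$
This again contradicts (3.3), and proves (3).

Finally, $\eta^3=4\theta_1$. Suppose $\iota\eta^3=0$, and take $l=1$ and $h=4$. Then (3.4) gives $v(w_0)=2$ and $v(w_1)\ge3$, while (3.3) gives $8w_0=-(d/3)w_1$. Hence $v(d)\le2$. This proves (4). ∎

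## 4. Families over spheres

Let $N$ be the Gompf nucleus of $K3$, that is, a neighbourhood of a cusp fibre and a section. It is simply connected, its intersection form is hyperbolic, and its boundary is a homology sphere. For odd $p\ge3$, let $N_p$ be its logarithmic transform of multiplicity $p$. This is simply connected, and its multiple fibre has non-zero homology class. See [GS] for these facts. Put $R=N\#W$.

The following lemma is standard; compare [G1].

**Lemma 4.1.** *There is a diffeomorphism $\phi_p:N_p\#W\to R$ that is the identity near the boundary and on $H_2(W)$.*

*Proof.* The transform is $S^1$ times $p$-surgery on the core of a solid torus, and we may take this core to be a vanishing cycle. Its trace is a relative cobordism with one 2-handle and one 3-handle.

The vanishing disc has framing $-1$ and $p$ is odd, so the middle level is $N\#W$. Seen from the other end, the middle level is the sum of $N_p$ with an $S^2$-bundle over $S^2$. This bundle is $W$, because the middle level is spin.

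It remains to correct the map on homology. By Wall [W1], every automorphism of the form of $N\#W$ is induced by a diffeomorphism. Wall's diffeomorphisms are supported in the interior. ∎

Let $S\subset W$ be the diagonal, a sphere of square $+2$, and put $S'=\phi_p(S)$. Let $\tau$ and $\tau'$ be the Dehn twists of $R$ along $S$ and $S'$. Each acts on homology as the reflection in $[S]=[S']$. Put $\gamma=\tau^{-1}\tau'$.

**Lemma 4.2.** *Relative to the boundary, $\gamma$ is topologically isotopic to the identity in $R$, and smoothly isotopic to the identity in $R\#W$.*

*Proof.* Consider a compact simply connected 4-manifold with homology sphere boundary. A homeomorphism that fixes the boundary and acts trivially on homology is isotopic to the identity relative to the boundary [OP]. This gives the first claim.

The spheres $S$ and $S'$ are homologous, and each has a dual sphere of square zero. So they are non-characteristic and have simply connected complements. By [AKMRS], such spheres become smoothly isotopic after one sum with $W$. Their Dehn twists then become isotopic too. ∎

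**Proposition 4.3.** *Let $M$ be a closed simply connected symplectic 4-manifold with $b^+(M)\ge3$ that contains $n\ge1$ disjoint copies of $N$. Let $Y=M\#nW$, and let $D\subset Y$ be a ball. There are infinitely many distinct spin$^c$ structures $\mathfrak s_p$ with $c_1(\mathfrak s_p)^2=c_1^2(M)$, and classes $\alpha_p\in\pi_nB\mathrm{Diff}(Y\,\mathrm{rel}\,D)$, such that:*

1. *$\alpha_p$ is trivial in $\pi_nB\mathrm{Homeo}(Y\,\mathrm{rel}\,D)$;*
2. *the families Seiberg–Witten invariant of $(\alpha_p,\mathfrak s_p)$ is odd.*

*Proof.* The manifold $Y$ contains disjoint copies $R_1,\dots,R_n$ of $R$, which we may take disjoint from $D$. Fix an odd $p\ge3$. Let $\tau_i,\tau_i',\gamma_i$ be the corresponding diffeomorphisms supported in $R_i$.

Let $t_i\in H^2(Y)$ be dual to the image of the multiple fibre under $\phi_p$ in $R_i$. Let $K$ be the canonical class of $M$, and define $\mathfrak s_p$ by
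$$c_1(\mathfrak s_p)=c_p=K+(p-1)(t_1+\dots+t_n).$$

The group $H_2(N)$ is spanned by two tori of square zero: a fibre, and the resolved union of a fibre and the section. By the adjunction inequality, every basic class of $M$ vanishes on each nucleus. This applies to $K$, since $SW(M,K)=\pm1$ [Ta].

It follows that $c_p^2=K^2$, so $(Y,\mathfrak s_p)$ has formal dimension $-n$. The restriction $c_p|_{R_1}$ is non-zero and divisible by $p-1$, so infinitely many of the $\mathfrak s_p$ are distinct. All $\tau_i$ and $\tau'_i$ preserve $\mathfrak s_p$.

Since $b^+(Y)\ge n+2$, Konno [Ko1] provides a class $\mathbb{SW}\in H^n(B\mathrm{Diff}(Y,\mathfrak s_p);\mathbb Z/2)$. Its value on a family over a closed $n$-manifold is the mod 2 families invariant.

*Step 1: a family over a torus.* The commuting diffeomorphisms $\gamma_1,\dots,\gamma_n$ define a family over $T^n$. For $I\subset\{1,\dots,n\}$, let $T_I^n$ be the family defined by the $\tau_i'$ for $i\in I$ and the $\tau_i$ for $i\notin I$.

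In the first mod 2 homology of the free group on $\tau_i,\tau_i'$, we have $[\gamma_i]=[\tau_i]+[\tau'_i]$. The product of these $n$ free groups maps to $\mathrm{Diff}(Y,\mathfrak s_p)$. Taking cross products gives
$$[T^n]=\sum_I[T^n_I]\quad\text{in }H_n(B\mathrm{Diff}(Y,\mathfrak s_p);\mathbb Z/2).$$

Let $M_I$ be the logarithmic transform of $M$ in the nuclei indexed by $I$. The maps $\phi_p$ identify $T^n_I$ with the fibrewise sum of the trivial $M_I$-family and an $nW$-family. Under this identification $c_p$ is a class on $M_I$ of formal dimension zero, and it vanishes on $nW$.

The bundle $H^+(nW)$ is the sum of the $n$ coordinate Möbius bundles, so its class $w_n$ is non-zero. The gluing formula of Baraglia and Konno [BK1, Theorem 1.1] gives
$$\langle\mathbb{SW},[T^n_I]\rangle=SW(M_I,c_p)\,\langle w_n(H^+(nW)),[T^n]\rangle=SW(M_I,c_p)\pmod2.$$

The logarithmic transform formula [FS] states that
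$$SW_{M_I}=SW_M\cdot\prod_{i\in I}\big(e^{(p-1)t_i}+e^{(p-3)t_i}+\dots+e^{-(p-1)t_i}\big).$$
Since the basic classes of $M$ vanish on the nuclei, $SW(M_I,c_p)$ is $\pm1$ for $I=\{1,\dots,n\}$ and is zero otherwise. Hence $\langle\mathbb{SW},[T^n]\rangle=1$.

*Step 2: from the torus to a sphere.* By joining the $R_i$ with tubes, choose connected compact codimension-zero submanifolds $R_1=U_1\subset U_2\subset\dots\subset U_n$. We require that $U_j$ contains $R_j$ and misses $R_{j+1},\dots,R_n$ and $D$.

Let $G_j$ be the group of homologically trivial diffeomorphisms of $Y$ supported in $U_j$. Let $H_j$ be the group of homeomorphisms supported in $U_j$. We construct based maps $a_j:S^j\to BG_j$ with two properties:

* the mod 2 homology class of $a_j$ is that of the torus defined by $\gamma_1,\dots,\gamma_j$;
* $a_j$ is null-homotopic in $BH_j$.

By Lemma 4.2, we may take $a_1$ to be the loop $\gamma_1$.

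Let $j\ge2$. Since $\gamma_j$ commutes with $G_{j-1}$, we have a map
$$F:S^{j-1}\times S^1\xrightarrow{a_{j-1}\times1}BG_{j-1}\times B\mathbb Z\longrightarrow BG_j.$$
The region $U_j$ contains a copy of $R_j\#W$, formed using the summand $W$ of $R_1$. By Lemma 4.2, $\gamma_j$ is therefore isotopic to the identity in $G_j$. So $F$ extends to a map $\bar F$ on
$$(S^{j-1}\times S^1)\cup(*\times D^2).$$

This space is $S^{j-1}\times D^2$ with its open top cell removed. Let $a_j$ be the composite of the attaching map of that cell with $\bar F$. The cellular boundary of the top cell is $\pm[S^{j-1}\times S^1]$, which gives the first property.

The diffeomorphism $\gamma_j$ also commutes with $H_{j-1}$. So a based null-homotopy of $a_{j-1}$ in $BH_{j-1}$ deforms $\bar F$ in $BH_j$, relative to $*\times D^2$, to a map that factors through the projection to $D^2$. This gives the second property.

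Set $\alpha_p=[a_n]$. It has the required properties by Step 1. ∎

## 5. Realising all large stabilisations

The next argument follows the dissolution method of Hanke, Kotschick and Wehrheim [HKW].

**Proposition 5.1.** *Let $X$ be closed and simply connected. For all sufficiently large $g$ with $b^+(X_g)$ even, there is a simply connected symplectic manifold $M$ with $M\#W\cong X_g$ that contains 23 disjoint copies of $N$.*

*Proof.* We use symplectic sums along tori of square zero [G2]. Both $c_1^2$ and $\sigma$ are additive under such sums. We always choose the normal framings so that the spin structures match.

Call a closed simply connected spin symplectic manifold a *block* if it contains a symplectic torus of square zero with simply connected complement. The sum of a simply connected manifold with a block is simply connected, by van Kampen's theorem. We need three blocks.

* The surface $K3$ contains three disjoint nuclei whose tori are simultaneously symplectic [GM, G2]. So $K3$ is a block. Any simply connected spin sum with $K3$ along one of these tori is again a block, by using a second nucleus.
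* J. Park [Pa] constructs simply connected spin symplectic manifolds of arbitrarily large signature that contain a symplectic torus of square zero. Summing one with $K3$ gives a block $Z$ with $\sigma(Z)=16s>0$ and $c_1^2(Z)=8h_0>0$.
* In the product of two genus two surfaces, take standard curves $a_i,b_i$ and $a_i',b_i'$ on the factors. The tori $a_1\times a_1'$, $b_1\times a_2'$, $a_2\times b_1'$, $b_2\times b_2'$ are disjoint, Lagrangian and homologically independent. A perturbation of the form makes them symplectic [G2]. Summing with $K3$ along each kills the fundamental group. The result is a block $Q$ with $c_1^2(Q)=8$ and $\sigma(Q)=-64$.

Choose $u\ge0$ with $\sigma(X)+u=16\sigma_0$ for an integer $\sigma_0$. Take $u=0$ if $X$ is spin, and $u>0$ otherwise. For a large integer $h$, write
$$h=ah_0+t\quad(0\le t<h_0),\qquad e=sa-4t-\sigma_0.$$
Sum one $K3$, along parallel fibres, with $a$ copies of $Z$, $t$ copies of $Q$ and $e-1$ further copies of $K3$. The result has signature $16\sigma_0$ and $c_1^2=8h$. Blow it up $u$ times, away from the unused nuclei, to obtain $M$.

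The manifold $M$ has the signature and parity of $X$. It contains at least $e$ disjoint nuclei, and $e\to\infty$ as $h\to\infty$. Moreover $b^+(M)=2h-1-4\sigma_0$ takes every sufficiently large odd value. It remains to show that $M\#W$ is a stabilisation of $X$.

For a simply connected spin torus sum of simply connected manifolds, the Mandelbaum–Gompf lemma [G1] gives
$$(M_1\#_TM_2)\#W\cong M_1\#M_2\#2W.$$
(Both sides are the middle level of the standard spin cobordism from $M_1\sqcup M_2$ to the sum, which has handles of indices $1,2,2,3$.)

Fix $a_0\ge0$ such that $e_t=sa_0-4t-\sigma_0\ge0$ for all $t<h_0$. Repeated use of the lemma gives
$$M\#W\cong A_t\ \#\ (a-a_0)(Z\#sK3)\ \#\ (a+t+e)W,$$
where $A_t=a_0Z\#tQ\#e_tK3\#u\overline{\mathbb{CP}}{}^2$.

Closed simply connected 4-manifolds with the same signature and parity are stably diffeomorphic [W2]. There are only finitely many $A_t$. So there is $\ell$, independent of $h$, such that each $A_t\#\ell W$ is a stabilisation of $X$, and $Z\#sK3\#\ell W$ is a sum of at least $\ell$ copies of $W$.

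Once $a+t+e\ge\ell$, we can remove the copies of $Z\#sK3$ one at a time, and then replace $A_t$ by $X$. ∎

Let $Y$ be closed and simply connected, put $b=b^+(Y)$, and let $\xi\in\pi_{n+2d-b-1}P_d$. We say that **$Y$ realises $\xi$ over $S^n$** if the following holds for infinitely many $\mathfrak s$ with $c_1(\mathfrak s)^2>0$ and Dirac index $d$. There is a topologically trivial spin$^c$ family over $S^n$ with fibre $(Y,\mathfrak s)$ and trivialised index bundles, whose class (2.1) vanishes at the base point and equals an odd multiple of $\xi$.

By naturality, for any based map $f:S^m\to S^n$,
$$Y\text{ realises }\xi\text{ over }S^n\ \Longrightarrow\ Y\text{ realises }\xi\circ f\text{ over }S^m.\tag{5.1}$$

**Proposition 5.2.** *Let $g$ be sufficiently large, $Y=X_g$ and $b=b^+(Y)$.*

1. *If $1\le n\le23$ and $n\equiv b+1\pmod2$, then $Y$ realises $\iota\in\pi_0P_d$ over $S^n$, where $d=(b+1-n)/2$.*
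2. *If $n\in\{1,2\}$ and $n\equiv b+2\pmod4$, then $Y$ realises $\iota\eta\in\pi_1P_d$ over $S^n$, where $d=(b+2-n)/2$.*

*Proof.* (1) Proposition 5.1, applied to $X_{g-n+1}$, gives $Y\cong M\#nW$. For large $g$ we have $b^+(M)\ge3$ and $c_1^2(M)=4+4b^+(M)+\sigma(X)>0$. Take the families of Proposition 4.3. Their Dirac index has rank $(b^+(M)+1)/2=d$.

Stiefel–Whitney classes and rational Pontryagin classes are topological invariants. Under a topological trivialisation, those of the vertical tangent bundle are therefore pulled back from $Y$. In particular, the family has a spin$^c$ structure whose first Chern class is the pullback of $c_p$.

By the families index theorem, the Chern character of the Dirac index is constant. Since $K^0(S^n)$ is torsion-free, the index bundle is trivial. The bundle $H^+$ is trivial because the monodromy on cohomology is trivial. By (F1), $\Theta$ is an odd multiple of $\iota$.

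(2) Put $Y'=(X\#\overline{K3})_{g-22}$. By [W2], $Y'\#K3\cong Y$ for large $g$, and $b^+(Y')=b-3$. Apply (1) to $Y'$; the Dirac index is $d-2$. Along the fixed ball, form the fibrewise sum with the trivial spin $K3$-family. The resulting families are topologically trivial.

By the connected sum theorem ([Bau], and [Sz2, §6] or [To] for families), Szymik's class gets multiplied by the invariant of $K3$ in $\{S^{2\mathbb C},S^3\}^{\mathbb T}$. By (F2), so does $\Theta$.

The class $\iota$ comes from a map with target $S^{b-3}\wedge\mathbb T_+$. Under the Wirthmüller isomorphism, an equivariant stable map acts on such classes through its underlying non-equivariant class. For $K3$ that class is $\eta$ [Bau]. Hence $\Theta=\iota\eta$. ∎

## 6. Proofs of Theorems B and C

### Proof of Theorem B

Choose $g_0$ so that Proposition 5.2 holds for both orientations of $X$. It suffices to show that $Y$ realises a 2-locally non-zero class over $S^m$, where $m=k+1$.

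Since $k$ is not exceptional, we may orient $Y$ so that $b=b^+(Y)$ satisfies
$$m\ge7,\quad\text{or}\quad m\not\equiv b\pmod 4,\quad\text{or}\quad16\mid b.\tag{6.1}$$
Let $r\in\{0,1,2,3\}$ be the residue of $m-b-1$ modulo 4.

**Main case: $m\ge1,3,4,7$ for $r=0,1,2,3$ respectively.** Write $m-r=n+8j$. Take $j=0$ if $m-r\le19$, and take $12\le n\le19$ otherwise.

Then $n\equiv b+1\pmod4$, so $d=(b+1-n)/2$ is even. By Proposition 5.2(1), $Y$ realises $\iota\in\pi_0P_d$ over $S^n$, and it realises $\iota\in\pi_0P_{d-2}$ over $S^{n+4}$. Apply (5.1) to a map $f$ from $S^m$ chosen as follows. The target is $S^n$ unless stated otherwise.

| $r$ | $f$ for $j=0$ | $f$ for $j\ge1$ |
|---|---|---|
| 0 | identity | $\varepsilon_j$ |
| 1 | $\eta$ | $\mu_j$ |
| 2 | $\eta^2$ | $\eta\mu_j$ |
| 3 | $\nu$ | $\theta_{2j+1}$, or $\theta_{2j}$ with target $S^{n+4}$ |

For $j=0$ these maps exist, because $n\ge2$ when $r=1,2$, and $n\ge4$ when $r=3$. For $j\ge1$ they exist by Lemma 3.1. By Proposition 3.2, $\iota\circ f$ is 2-locally non-zero. In the last entry this holds for at least one of the two choices, and we make that choice.

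**Remaining cases.**

* Suppose $r=1$ and $m\le2$. Proposition 5.2(2), with $n=m$, realises $\iota\eta$ with $d$ even. This is non-zero by Proposition 3.2(1).
* Suppose $r=2$ and $m\le3$. Proposition 5.2(1), with $n=m$, realises $\iota$.
* Suppose $r=3$ and $m\le6$. Then (6.1) forces $16\mid b$, and so $m=4$. Proposition 5.2(2) realises $\iota\eta$ over $S^2$ with $d=b/2$ divisible by 8. Pulling back along $\eta^2:S^4\to S^2$ realises $\iota\eta^3$. This is non-zero by Proposition 3.2(4). ∎

### Proof of Theorem C

Let $\mathfrak s_1,\mathfrak s_2,\dots$ be the distinct spin$^c$ structures from Theorem B. Let $E_i\to S^{k+1}$ be the corresponding families, with clutching classes $x_i\in\mathcal K_k(Y)$.

(1) Suppose all the $x_i$ lie in a finitely generated subgroup of $\mathcal K_k(Y)$. Its generators define a $Y$-bundle over a finite wedge of $(k+1)$-spheres, with trivial monodromy on cohomology. Every $E_i$ is a pullback of this bundle.

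Choose a fibrewise metric on it. By (F3), for all but finitely many $i$, no fibre has a solution for $\mathfrak s_i$. Using the pulled-back metric, Theorem A gives $\Theta(E_i)=0$ for these $i$. This is a contradiction.

(2) Let $k\ge19$. Then we are in the main case above, with $n\ge12$ and $f$ not the identity. By Lemma 3.1 we may take $f$ to have 2-power order.

The classifying map of each $E_i$ factors through this one map $f$. So the order of $x_i$ divides that of $f$. The $x_i$ therefore generate an abelian 2-group of bounded exponent, which is infinite by the proof of (1). Such a group contains $\bigoplus_{\mathbb N}\mathbb Z/2$.

(3) Fix a metric $h\in\mathcal R$ and suppose the conclusion fails. Then there is a finite wedge $B$ of $k$-spheres and a based map $B\to\mathcal R$ that is surjective on $\pi_k$. Extend it to a map from the cone on $B$ to the contractible space of all metrics. Let $C$ be the compact image of this extension.

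Represent $x_i$ by a based map $\varphi:S^k\to\mathrm{Diff}(Y)$. The map $z\mapsto\varphi(z)^*h$ is homotopic in $\mathcal R$ to a map that factors through $B$.

Give $E_i$ the constant metric $h$ over one hemisphere. Over the other hemisphere, use this homotopy on a collar and fill in through the cone on $B$. Every fibre metric then has positive scalar curvature or belongs to $C$. By (F3) and Theorem A, $\Theta(E_i)=0$ for all but finitely many $i$. This is a contradiction. ∎

**Remark.** For $k\ge19$ our bundles are pulled back from spheres of smaller dimension. So every positive-degree characteristic class in ordinary cohomology vanishes on them, including the cohomological Seiberg–Witten classes.
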